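\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\Nf}{\mathfrak{N}}
\newcommand{\Pf}{\mathfrak{P}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\one}{\mathbf{1}}

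\begin{document}
\title[]{The largest prime factor of polynomial values and Tamagawa products over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integer polynomial which, over some totally real number field, has a factor of degree $2$ or $3$ with distinct roots. We prove that $f(n)$ has a prime factor of size $\gg(\log_2 n)^2/\log_4 n$, where $\log_k$ is the $k$-fold logarithm. This extends Pasten's theorem on $n^2+1$, in its sharpest known form, to all polynomials with at least two distinct roots that are real-rooted, cubic, or have abelian Galois group. For such polynomials in general, the previous bound was $(\log_2 n)^{1+o(1)}$. The main step is a polynomial bound, in terms of the conductor, for the Tamagawa product of an arbitrary elliptic curve over a totally real field. It comes from an integral Jacquet--Langlands map built from CM values of theta functions.
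\end{abstract}

\maketitle

\section{Introduction}

Write $\Pcal(m)$ for the greatest prime dividing a non-zero integer $m$ (put $\Pcal(\pm1)=1$), write $\rad(m)$ for the product of the primes dividing $m$, and let $\log_k$ be the $k$-fold logarithm. If $f\in\Z[x]$ has at least two distinct roots, then linear forms in logarithms give
\begin{equation}\label{EqnOld}
\Pcal(f(n))\ge \kappa\cdot\frac{\log_3 n}{\log_4 n}\cdot\log_2 n
\end{equation}
for large $n$, with $\kappa>0$ depending on $f$; see \cite{Haristoy,GyoryYu}. For $f=x^2+1$, Pasten \cite{Pasten24} obtained the much stronger bound $\kappa(\log_2n)^2/\log_3n$, and he recently sharpened it to $\kappa(\log_2n)^2/\log_4n$ in \cite{Pasten26}. Cuevas Barrientos and Pasten \cite{CuevasPasten} extended the first bound to quadratic polynomials and to certain cubics such as $ax^3+b$, and it is noted in \cite{Pasten26} that the second bound carries over to these. All these arguments need a family of elliptic curves over $\Q$ that degenerates only at the roots of $f$. For a general real-rooted polynomial, or a general cyclotomic one, we are not aware of anything better than \eqref{EqnOld}.

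Call a non-zero $f\in \Z[x]$ \emph{admissible} if, over some totally real number field, it has a factor of degree $2$ or $3$ without repeated roots.

\begin{theorem}\label{Thm1} Let $f$ be admissible. There is $\kappa>0$, depending on $f$, such that for all large $n$
$$
\Pcal(f(n))\ge \kappa\cdot\frac{(\log_2 n)^2}{\log_4 n}.
$$
\end{theorem}

A polynomial with at least two distinct roots is admissible in each of the following cases:
\begin{itemize}
\item[(i)] it has degree $2$ or $3$;
\item[(ii)] all its roots are real;
\item[(iii)] it has a non-real root $\alpha$ lying in a CM field (take the factor $(x-\alpha)(x-\bar\alpha)$).
\end{itemize}
Cases (ii) and (iii) cover every such polynomial with abelian Galois group, in particular every cyclotomic polynomial of degree larger than $1$.

We deduce Theorem \ref{Thm1} from the next inequality, which for $x^2+1$ is the main result of \cite{Pasten26}.

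\begin{theorem}\label{Thm2} Let $f$ be admissible. There is $\kappa>0$, depending on $f$, such that for all large $n$
$$
\log\rad(f(n))\cdot\log_2\Pcal(f(n))\ge \kappa\cdot(\log_2 n)^2
\qquad\text{and}\qquad
\rad(f(n))\ge\exp\left(\kappa\cdot\frac{(\log_2n)^2}{\log_3n}\right).
$$
\end{theorem}

There is also a version in two variables. For the form $xy(x+y)$, compare Corollary 1.5 of \cite{Pasten24}.

\begin{theorem}\label{Thm3} Let $\Phi\in\Z[x,y]$ be a non-zero binary form which, over some totally real number field, has a cubic factor with non-zero discriminant. There is $\kappa>0$, depending on $\Phi$, such that for all coprime integers $x,y$ with $\Phi(x,y)\neq0$ and $X=\max\{|x|,|y|\}$ large we have
$$
\Pcal(\Phi(x,y))\ge\kappa\cdot\frac{(\log_2X)^2}{\log_4X}.
$$
\end{theorem}

The passage from elliptic curves to prime factors follows \cite{Pasten24,Pasten26}: one shows that few primes have a large exponent, and then applies linear forms in logarithms. What is new is the following bound for the exponents.

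\begin{theorem}\label{Thm4} Let $F$ be a totally real number field. There is $\kappa>0$, depending only on $F$, such that for every elliptic curve $E$ over $F$, with minimal discriminant $\Delta$ and conductor of norm $N$, we have
$$
\prod_{\pf\ \mathrm{multiplicative}}\nu_\pf(\Delta)\le\kappa\cdot N^\kappa .
$$
\end{theorem}

An additive prime has Tamagawa number at most $4$, so the Tamagawa product of $E$ obeys a bound of the same shape. For $F=\Q$ and curves semistable outside a fixed set of primes, Theorem \ref{Thm4} is due to Pasten \cite{PastenShimura}, with an explicit exponent. That case is enough for our other theorems when the factor is defined over $\Q$. Its proof uses $X_0(N)$, $q$-expansions and the Manin constant, and none of these is available on Shimura curves over other fields.

We work instead with definite quaternion algebras. Let $\phi$ and $\phi'$ be the primitive integer-valued eigenforms attached to $E$ on two such algebras, the second ramified at more primes than the first. The method of Ribet and Takahashi \cite{RibetTakahashi} shows that $\|\phi\|^2/\|\phi'\|^2$ is at least the product of the exponents $\nu_\pf(\Delta)$ at the additional primes, up to a power of $N$. (For formulas of this kind over totally real fields at a fixed odd prime, see Moakher \cite{Moakher}.) On the other hand, we construct a matrix of algebraic integers, of size and height polynomial in $N$, that sends $\phi'$ to a non-zero multiple of $\phi$. This bounds the ratio by a power of $N$. The matrix is a value at a CM point of the theta kernel studied by Ichino and Prasanna \cite{IP}. The idea of comparing periods on different quaternion algebras through the integrality of this theta correspondence is theirs, and builds on work of Harris \cite{Harris}.

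Let us be explicit about what is not achieved. For $n^2+1$ itself, Theorem \ref{Thm1} has the same order as \cite{Pasten26}; the improvement is in the range of polynomials. One expects the theorem for every $f$ with two distinct roots, but we do not reach, for instance, $x^5-2$. Finally, we discard finitely many $j$-invariants by means of Faltings' theorem, so our constants are not effective.

\section{Preliminaries}

We write $\Nm\mathfrak a$ for the norm of an ideal, $\nu_\pf$ for the $\pf$-adic valuation, and $h$ for the absolute logarithmic height. From \S\ref{SecEll} to the end of Section \ref{SecTheta}, $F$ is a totally real field of degree $d$ with adele ring $\A$, and all implied constants depend only on $F$. A hat denotes finite-adelic completion. On a quaternion algebra, $\nr$ is the reduced norm, a bar is conjugation, and a superscript $1$ denotes elements of norm $1$.

\subsection{Bounds coming from linear forms in logarithms}
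Let $k$ be a number field, with absolute values $|\cdot|_v$ normalized for the product formula. Let $\Nm v$ be the norm of $v$ if $v$ is finite, and $2$ otherwise. We use the following form of Theorem 4.2.1 in \cite{EvertseGyory}.

\begin{theorem}[Approximation bound]\label{ThmLFL} There is $K$, depending only on $[k:\Q]$, with the following property. If $\xi\ne1$ is a root of unity times a product of integral powers of $\xi_1,\dots,\xi_m\in k^\times$, then for every place $v$
$$
-\log|1-\xi|_v\le K^{m+1}\cdot\Nm v\cdot\log\big(\Nm v\cdot(2+h(\xi))\big)\prod_{j=1}^m\max\{1,h(\xi_j)\}.
$$
\end{theorem}

\subsection{Elliptic curves over totally real fields}\label{SecEll}

\begin{lemma}\label{LemmaIsog} There is a finite set $\mathcal J\subset F$ such that every elliptic curve $E/F$ with $j(E)\notin\mathcal J$ and with a prime $\pf$ of multiplicative reduction satisfies:
\begin{itemize}
\item[(i)] $E$ is modular;
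\item[(ii)] every cyclic $F$-isogeny from $E$ has degree $\ll \Nm\pf^7$.
\end{itemize}
\end{lemma}
\begin{proof} Item (i) is Theorem 5 of \cite{FLS}. For (ii), fix $\ell_0$ large in terms of $F$. For each prime $\ell\le\ell_0$ the curve $X_0(\ell^6)$ has genus at least $2$, and we put in $\mathcal J$ the $j$-invariants of its finitely many $F$-points. This bounds the contribution of these primes.

Suppose that $\ell>\ell_0$ divides the degree. As $F$ contains no imaginary quadratic field, Theorem 1 of \cite{LV} says that the character $\chi$ of any $F$-rational $\ell$-isogeny satisfies $\chi^{12}=\mathrm{cyc}^6$, where $\mathrm{cyc}$ is the cyclotomic character modulo $\ell$. If $\pf\nmid\ell$, the Tate curve gives $\chi^{12}(\mathrm{Frob}_\pf)\in\{1,\Nm\pf^{12}\}$. Hence in all cases $\ell$ divides $\Nm\pf(\Nm\pf^6-1)$.

It remains to show that $\ell^2$ does not divide the degree. If it did, an isogenous curve $E'$ would have two independent $\ell$-isogenies, whose characters have the same $12$th power. Over some extension $K/\Q_\ell$ of degree $O(1)$, the curve $E'$ would then be semistable with Galois acting on $E'[\ell]$ by scalars. For ordinary or multiplicative reduction this is impossible, since inertia acts through the distinct characters $1$ and $\mathrm{cyc}$. For supersingular reduction, the parameters of the $\ell^2-1$ points of order $\ell$ have positive valuations adding up to that of $\ell$. So $K(E'[\ell])$ has degree at least $\ell^2-1$ over $\Q_\ell$, while its degree over $K$ is at most $\ell-1$. This is impossible for $\ell_0$ large.
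\end{proof}

\begin{lemma}\label{LemmaEis} Let $E/F$ be an elliptic curve. If a positive integer $g$ divides $\#E(O_F/\lf)$ for all but finitely many narrowly principal primes $\lf$, then $g\ll1$.
\end{lemma}
\begin{proof} Over the narrow Hilbert class field of $F$, the divisibility holds for a set of primes of density $1$. By Theorem 2 of \cite{Katz}, $g$ divides the order of the torsion subgroup of an isogenous curve over that field. This order is bounded by \cite{Merel}.
\end{proof}

We also use the exponential bound $\log\Nm\Delta\ll N^{O(1)}$, valid for all elliptic curves over $F$ \cite{vK}.

\subsection{Definite quaternion algebras}\label{SecDef}
Assume that $d$ is even. Let $E/F$ be a curve as in Lemma \ref{LemmaIsog}, with minimal discriminant $\Delta$, conductor $\Nf$ of norm $N\ge2$, traces of Frobenius $a_\lf$, and automorphic representation $\pi$.

Let $D$ be a product of an even number of distinct multiplicative primes. Let $B_D$ be the totally definite quaternion algebra of discriminant $D$, let $\Ocal_D$ be an Eichler order of level $\Nf/D$, and put
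$$
X_D=B_D^\times\backslash\hat B_D^\times/\hat F^\times\hat\Ocal_D^\times .
$$
By the Jacquet--Langlands correspondence and the theory of newforms, the functions on $X_D$ with $T_\lf\phi=a_\lf\phi$ for almost all $\lf$ form a line. Let $\phi_D$ be a generator whose values are integers with no common factor. Let $\|\phi_D\|$ be its $L^2$-norm for the probability measure induced by Haar measure. Changing $\Ocal_D$ only translates $\phi_D$.

Finite subgroups of $B_D^\times/F^\times$ have order $O(1)$. So, by Eichler's mass formula, every point of $X_D$ has measure at least $N^{-O(1)}$, and
\begin{equation}\label{EqnNorms}
\|\phi_D\|\le\max|\phi_D|\le N^{O(1)}\|\phi_D\|.
\end{equation}

\begin{lemma}\label{LemmaReps} Write $B=B_D$ and $\Ocal=\Ocal_D$, and let $g\in\hat B^\times$. The set $B^1\backslash\hat B^1g/\hat\Ocal^1$ has $N^{O(1)}$ elements. If $\Nm\lf$ exceeds a suitable power of $N$, with exponent depending only on $F$, then each element is represented by some $gs$ with $s\in B^1_\lf$ and $\lf s\subseteq\Ocal_\lf$.
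\end{lemma}
\begin{proof} The mass formula gives the count, and shows that each point has probability at least $N^{-O(1)}$. Let $T$ be the averaging operator attached to the double coset of $\diag(\varpi_\lf,\varpi_\lf^{-1})$. By strong approximation, the functions orthogonal to the constants lie in infinite-dimensional automorphic representations of $B^1$. These come from cuspidal representations of $\GL_2$ \cite{LL}. By the bound of Gelbart and Jacquet \cite{GJ}, $T$ has norm $O(\Nm\l f^{-1/2})$ on them. For any two points $y,y'$ we get $\langle T\one_y,\one_{y'}\rangle\ge N^{-O(1)}-O(\Nm\lf^{-1/2})>0$. Take one of them to be the class of $g$.
\end{proof}

\subsection{Reduction of Shimura curves}\label{SecShim}
Keep this notation, and let $\pf\ne\qf$ be multiplicative primes not dividing $D$. Let $\mathcal B$ be the quaternion algebra ramified at $D\pf$ and at all real places but one. Let $U\subset\hat{\mathcal B}^\times/\hat F^\times$ be the level given by an Eichler order of level $\Nf/D\pf$. Obtain a normal subgroup $U'\subset U$ by imposing a torsion-free principal congruence subgroup at an auxiliary prime not dividing $\Nf$. Let $X'_D$ and $X'_{D\pf\qf}$ be the sets of \S\ref{SecDef} with the same auxiliary level imposed.

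Let $Y/F$ be the Shimura curve of level $U'$ and let $J=\mathrm{Pic}^0(Y)$. By \cite{CarayolGal} and Faltings' isogeny theorem, the factor attached to $\pi$ in level $U$ pulls back to an elliptic curve $E'\subseteq J$ that is $F$-isogenous to $E$. On $E'$, the group $U/U'$ acts trivially and almost all $T_\lf$ act as $a_\lf$.

The following description is due to Carayol and Jarvis at $\qf$ \cite{Carayol,Jarvis}, and to \v{C}erednik, Drinfeld and Varshavsky at $\pf$ \cite{Varshavsky}. See also \S1 of \cite{Nekovar}.

\begin{theorem}[Dual graphs]\label{ThmGraphs} The curve $Y$ has regular semistable models at $\pf$ and $\qf$. The dual graphs of their geometric special fibres are bipartite, with sets of edges $X'_D$ and $X'_{D\pf\qf}$ respectively. These identifications and the bipartitions are compatible with $U/U'$ and with almost all $T_\lf$. Moreover:
\begin{itemize}
\item[(i)] $J$ has split toric reduction over the unramified quadratic extension of $F_\pf$;
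\item[(ii)] at $\qf$, each connected component of the graph has exactly two vertices.
\end{itemize}
\end{theorem}

\subsection{The theta correspondence}\label{SecIP}
Let $B_1,B_2$ be totally definite quaternion algebras over $F$, and let $B_3$ be a totally indefinite quaternion division algebra, with $B_1\otimes B_2\otimes B_3\cong M_8(F)$. The simple module $W$ of this algebra carries a symplectic form $\langle\, ,\rangle$ whose adjoint involution is conjugation on each $B_i$. This form is preserved by the group
$$
\HH=\{(a,b,h)\in B_1^\times\times B_2^\times\times B_3^\times:\ \nr(a)\nr(b)\nr(h)=1\}.
$$
Let $Z\subset\HH$ consist of the triples of scalars with product $1$. Let $\psi$ be the standard character of $\A/F$. Let $\rho$ be the Heisenberg representation of $W(\A)$ on the Schwartz space $\Scal=\otimes_v\Scal_v$, so that $\rho(w)\rho(w')=\psi(\frac12\langle w,w'\rangle)\rho(w+w')$. Up to scaling there is a unique $\rho(W)$-invariant functional $\theta$ on $\Scal$. In any rational Schr\"odinger model it is the sum over the rational points.

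The next result is due to Ichino and Prasanna \cite[Chapters 2--5 and Appendix C]{IP}, who phrase it in terms of quaternionic unitary groups. Item (iii) is their theorem that the theta lift of $\pi_3$ is $\pi_1\boxtimes\pi_2$.

\begin{theorem}[Theta correspondence]\label{ThmIP} There is a representation $\omega$ of $\HH(\A)$ on $\Scal$, satisfying $\omega(g)\rho(w)\omega(g)^{-1}=\rho(gw)$, with the following properties.
\begin{itemize}
\item[(i)] $Z(\A)$ acts trivially, and $\theta$ is invariant under $\HH(F)$.
\item[(ii)] At a place $v$, choose one of the three algebras that is split, list it last, and identify the other two with an algebra $A$. Then $W_v=A\otimes F_v^2$ and $\Scal_v=\Scal(A)$. The group $\SL_2(F_v)$ acts by the Weil representation of $(A,\nr)$, so that $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ multiplies by $\psi(t\,\nr(x))$. Moreover, with $t=\nr(ab)$,
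$$
\omega\big(a,b,\diag(t^{-1},1)\big)\varphi(x)=|t|^{-1}\varphi(a^{-1}x\bar b^{-1}).
$$
\item[(iii)] If a cuspidal representation of $\mathrm{PGL}_2(\A)$ has Jacquet--Langlands transfers $\pi_i$ to all three $B_i^\times$, then the following form on $\Scal\times\pi_1\times\pi_2\times\pi_3$ is not identically zero:
$$
\mathcal I(\varphi,f_1,f_2,f_3)=\int_{Z(\A)\HH(F)\backslash\HH(\A)}\theta(\omega(a,b,h)\varphi)f_1(a)f_2(b)f_3(h).
$$
\end{itemize}
\end{theorem}

\subsection{Theta constants at CM points}
For $\alpha,\beta\in\Q$ put
$$
u_{\alpha,\beta}(\tau)=\frac1{\eta(\tau)}\sum_{x\in\Z+\alpha}\exp(\pi ix^2\tau+2\pi ix\beta),
$$
where $\eta$ is Dedekind's function.

\begin{lemma}\label{LemmaSiegel} If $\tau$ is imaginary quadratic, then $u_{\alpha,\beta}(\tau)$ is an algebraic integer. For every automorphism $\sigma$ of $\overline\Q$ we have $|\sigma u_{\alpha,\beta}(\tau)|\ll\max\{1,|\sigma j(\tau)|\}^{1/24}$, with an absolute implied constant.
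\end{lemma}
\begin{proof} By the triple product formula, $u_{\alpha,\beta}$ is zero or a root of unity times a Siegel function. The $12Q$-th powers of the Siegel functions of level $Q$ are the roots of a monic polynomial over $\Z[j]$; see Chapter 2 of \cite{KL}. This gives integrality. It also shows that $|\sigma u_{\alpha,\beta}(\tau)|=|u_{\alpha',\beta'}(\tau')|$ for some $\alpha',\beta'$, where $\tau'$ lies in the standard fundamental domain and $j(\tau')=\sigma j(\tau)$. There the series is $O(1)$ and $|\eta(\tau')|^{-24}\ll\max\{1,|j(\tau')|\}$.
\end{proof}

\begin{lemma}\label{LemmaCM} Let $\delta_0$ be an odd squarefree positive integer. For at least one $\delta\in\{\delta_0,2\delta_0\}$, every elliptic curve with an isogeny of degree $n$ to $\C/\Z[\sqrt{-\delta}]$ has $h(j)\ll\log(2n\delta_0)$.
\end{lemma}
\begin{proof} By Landau's theorem \cite[Theorem 11.7]{MV}, the $L$-function of one of the two fields $\Q(\sqrt{-\delta})$ has no real zero within $c/\log(2\delta_0)$ of $1$, where $c>0$ is absolute. For that field $L'/L(1,\chi)\ll\log(2\delta_0)$ by \cite[Theorem 11.4]{MV}. By the Chowla--Selberg formula, a curve with CM by its maximal order has Faltings height $\frac14\log\delta+\frac12L'/L(1,\chi)+O(1)$. An isogeny of degree $n$ changes the Faltings height $h_{\rm Fal}$ by at most $\frac12\log n$, and $h(j)\ll\max\{1,h_{\rm Fal}\}$.
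\end{proof}

\section{Exponents of the discriminant, part 1: Shimura curves}

In this section and the next we keep the notation of \S\ref{SecDef}. The following proposition is a form of the Ribet--Takahashi formula. The bound for $j_\pf$ in its proof is the argument of Papikian and Rabinoff \cite{PR}.

\begin{proposition}\label{PropRT} Let $\pf\neq\qf$ be multiplicative primes not dividing $D$. Then
$$
\nu_\pf(\Delta)\,\nu_\qf(\Delta)\cdot\|\phi_{D\pf\qf}\|^2\ll\Nm\pf^{18}\cdot\|\phi_D\|^2.
$$
\end{proposition}
\begin{proof} Let $s:E'\to J$ be the inclusion of \S\ref{SecShim}, let $s^\vee:J\to E'$ be its dual, and let $m$ be the positive integer $s^\vee s$. For $\rf\in\{\pf,\qf\}$, let $e_\rf$ be the valuation of the minimal discriminant of $E'$ at $\rf$.

The character group of the toric part of $J$ at $\rf$ is the group $H_1$ of integral cycles on the dual graph. Its monodromy pairing is the restriction of the standard inner product on functions on the edges \cite[Expos\'e IX]{SGA7}. The character group of $E'$ is $\Z$, with $\langle1,1\rangle=e_\rf$. Put $c_\rf=(s^\vee)^*(1)\in H_1$. Functoriality of the pairing gives
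\begin{equation}\label{EqnMono}
\langle c_\rf,y\rangle=e_\rf\cdot s^*(y)\quad\text{for all }y\in H_1,\qquad\text{hence}\qquad\langle c_\rf,c_\rf\rangle=m\,e_\rf.
\end{equation}
The function $c_\rf$ is invariant under $U/U'$ and has Hecke eigenvalues $a_\lf$. By Theorem \ref{ThmGraphs} we therefore have $c_\pf=\pm j_\pf\phi_D$ and $c_\qf=\pm j_\qf\phi_{D\pf\qf}$ with positive integers $j_\pf,j_\qf$. Eliminating $m$ and using the mass formula, we get
\begin{equation}\label{EqnRT}
\frac{\|\phi_D\|^2}{\|\phi_{D\pf\qf}\|^2}=\frac{\#X'_{D\pf\qf}}{\#X'_D}\cdot\frac{j_\qf^2e_\pf}{j_\pf^2e_\qf},
\qquad
\frac{\#X'_{D\pf\qf}}{\#X'_D}=\frac{(\Nm\pf-1)(\Nm\qf-1)}{(\Nm\pf+1)(\Nm\qf+1)}\ge\frac19 .
\end{equation}

We claim that $j_\qf\gg e_\qf$. By item (ii) of Theorem \ref{ThmGraphs}, the difference of two edges in the same connected component is a cycle. So \eqref{EqnMono} shows that $c_\qf$ modulo $e_\qf$ is a function of the geometric connected component of $Y$. Being $U$-invariant, it descends to the set of components in level $U$, which is a quotient of the narrow class group. Thus $T_\lf c_\qf\equiv(\Nm\lf+1)c_\qf$ modulo $e_\qf$ for almost all narrowly principal $\lf$. As $\phi_{D\pf\qf}$ is primitive, $e_\qf$ divides $j_\qf(\Nm\lf+1-a_\lf)$ for these $\lf$. Lemma \ref{LemmaEis} gives the claim.

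Next we claim that $j=j_\pf$ satisfies $j\ll\Nm\pf^2$. Over the unramified quadratic extension $K$ of $F_\pf$ we have uniformizations $E'=\mathbb G_m/q^\Z$ and $J=T/H_1$, with $T$ a split torus. The map $s$ lifts to $\tilde s:\mathbb G_m\to T$, and $\tilde s(q)$ is the period $c_\pf$. As $H_1$ is saturated among the integer-valued functions on edges, $\tilde s(q)=\gamma^j$ for a period $\gamma$. Hence $\tilde s(q^{1/j})\gamma^{-1}\in T[j]$. Also $\tilde s(\mu_j)\subseteq T[j]$. So $s$ embeds $E'[j]$ in the subgroup $T[j]$ of $J$, on which the Galois group of $K$ acts by the cyclotomic character. But $E'[j]$ has the quotient $\Z/j\Z$ with trivial action. Therefore $\mu_j\subset K$, which gives the claim.

Finally, Lemma \ref{LemmaIsog} gives $e_\rf\gg\nu_\rf(\Delta)/\Nm\pf^7$ for both $\rf$. Inserting these bounds in \eqref{EqnRT} proves the proposition.
\end{proof}

\section{Exponents of the discriminant, part 2: theta functions}\label{SecTheta}

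\begin{proposition}\label{PropJL} Suppose that the primes dividing $D$ are odd and unramified over $\Q$. Then
$$
\max|\phi_{(1)}|\le N^{O(1)}\max|\phi_D|.
$$
\end{proposition}

We may assume $D\ne(1)$. We apply \S\ref{SecIP} with $B_1=B_{(1)}$, $B_2=B_D$, and $B_3$ the totally indefinite algebra of discriminant $D$. The representation $\pi$ transfers to all three. Define $\varphi=\otimes\varphi_v$, and Eichler orders $\Ocal_1\subset B_1$ and $\Ocal_2\subset B_2$, as follows.
\begin{itemize}
\item For $v$ real, the split algebra is $B_3$, and $\varphi_v(x)=\exp(-2\pi\,\nr(x))$.
\item For finite $v\nmid D$, we take $B_3$ as the split algebra, so $A=M_2(F_v)$. Let $\Ocal_v\subset A$ be an Eichler order of level $\Nf$. Put $\Ocal_{1,v}=\Ocal_{2,v}=\Ocal_v$ and $\varphi_v=\one_{\Ocal_v}$.
\item For $v\mid D$, the split algebra is $B_1$, and $A$ is a division algebra with maximal order $\Ocal_v$. Let $\Ocal_{1,v}$ consist of the integral matrices that are upper triangular modulo $v$. Put $\Ocal_{2,v}=\Ocal_v$ and $\varphi_v=\one_{\Ocal_v}$.
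\end{itemize}
At almost all places the identifications are chosen to respect fixed global integral structures. We write $\phi_1=\phi_{(1)}$ and $\phi_2=\phi_D$, formed with these orders and viewed as functions on $B_i^\times(\A)$.

For $v\mid D$, the character $\psi_v$ is unramified, and $\nr$ is integral on $\Ocal_v$ and has valuation at least $-1$ on the dual lattice. Hence $\varphi_v$ is fixed by all elements of $\HH(F_v)$ lying in $\Ocal_{1,v}^\times\times\Ocal_v^\times\times\Ocal_v^\times$. It follows that $\varphi$ is fixed by every $(u_1,u_2,1)\in\HH(\A)$ with $u_i\in B_i^\times(F\otimes\R)\hat\Ocal_i^\times$.

Let $B_3^+(\A)$ be the group of elements of $B_3^\times(\A)$ with positive norm at all real places. For $a\in B_1^\times(\A)$ and $h\in B_3^+(\A)$, choose $b$ with $(a,b,h)\in\HH(\A)$ and put
\begin{equation}\label{EqnI}
I(a,h)=\int_{B_2^1\backslash B_2^1(\A)}\theta\big(\omega(a,b_1b,h)\varphi\big)\phi_2(b_1b)\,db_1 .
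\end{equation}
This does not depend on $b$. We normalize the measure so that $B_2^1(F\otimes\R)\hat\Ocal_2^1$ has volume $1$.

\begin{lemma}\label{LemmaEigen} There is a function $\lambda$ on $B_3^+(\A)$ such that $I(a,h)=\lambda(h)\phi_1(a)$.
\end{lemma}
\begin{proof} Every totally positive element of $F$ is a reduced norm from $B_2$, and every unit of $\hat O_F$ is one from $\hat\Ocal_2^\times$. So the invariance of $\theta$ and $\varphi$ shows that $I(\cdot,h)$ is a function on $X_{(1)}$.

Let $\lf\nmid\Nf$, with uniformizer $\varpi$. Choose matrices $\alpha_j$ of determinant $\varpi$ that represent both the left and the right cosets in the double coset defining $T_\lf$. Choose $b'$ with $\nr(a)\nr(b')\nr(h)=\varpi^{-1}$. Then
\begin{align*}
\sum_jI(a\alpha_j,h)&=\sum_j\int\theta\big(\omega(a\alpha_j,b_1b',h)\varphi\big)\phi_2(b_1b')\,db_1,\\
a_\lf I(a,h)&=\sum_j\int\theta\big(\omega(a,b_1b'\bar\alpha_j,h)\varphi\big)\phi_2(b_1b')\,db_1 .
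\end{align*}
For the second line, insert $a_\lf\phi_2(b_1b)=\sum_j\phi_2(b_1b\alpha_j)$ in \eqref{EqnI} and take $b=b'\bar\alpha_j$ in the $j$-th term. By item (ii) of Theorem \ref{ThmIP}, the two lines agree provided that
$$
\sum_j\one_{\alpha_j\Ocal_\lf}=\sum_j\one_{\Ocal_\lf\alpha_j}.
$$
Both sides vanish outside $\Ocal_\lf$. At an integral matrix, both equal $0$, $1$ or $\Nm\lf+1$ according as its rank modulo $\lf$ is $2$, $1$ or $0$. Thus $I(\cdot,h)$ has Hecke eigenvalues $a_\lf$, so it is a multiple of $\phi_1$.
\end{proof}

\begin{lemma}\label{LemmaNonzero} The function $\lambda$ is not identically zero.
\end{lemma}
\begin{proof} Integrating first over $B_2^1$, we see that it suffices to find $f_3$ with $\mathcal I(\varphi,\phi_1,\phi_2,f_3)\neq0$. By Theorem \ref{ThmIP}, the form $\mathcal I$ is non-zero on some pure tensors. At almost all places the first three have the same components as $\varphi,\phi_1,\phi_2$. We correct the other places one at a time. Fixing the components away from $v$ gives a non-zero $\HH(F_v)$-invariant local form.

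Let $v$ be real. By density we may assume that the Schwartz function is a polynomial times $\varphi_v$. As $\pi_{1,v}$ and $\pi_{2,v}$ are trivial, we may average it over $A^1\times A^1$, and the polynomial becomes a polynomial in $\nr(x)$. Such a function is obtained from $\varphi_v$ by the action of the Lie algebra of $\SL_2(\R)$, and this action can be moved to $f_3$.

Let $v$ be finite. Denote by $\sigma$ the representation on the chosen split algebra, and by $\sigma'$ the common representation on the two copies of $A^\times$. The local form gives a non-zero equivariant map
$$
\Scal(A)\otimes\sigma'\otimes\sigma'\longrightarrow\sigma^\vee .
$$
It is onto, because $\HH(F_v)$ surjects onto $\GL_2(F_v)$ and $\sigma$ is irreducible. Compose it with a $\psi$-Whittaker functional on $\sigma^\vee$. The result is non-zero, and by item (ii) of Theorem \ref{ThmIP} it depends only on the restriction of the Schwartz function to $A^1$. It is invariant under the pairs $(a,b)$ with $\nr(ab)=1$. These act transitively on $A^1$, and the stabilizer of $1$ consists of the pairs $(a,a/\nr(a))$. By Frobenius reciprocity and Schur's lemma, the functional is a non-zero multiple of
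$$
\varphi'\otimes u\otimes u'\longmapsto\int_{A^1}\varphi'(x)\,(u,\sigma'(x)u')\,dx,
$$
where $(\,,)$ is the invariant bilinear form on $\sigma'$. Let $u$ span the line fixed by $\Ocal_v^\times$. The value at $\varphi_v\otimes u\otimes u$ is $\mathrm{vol}(\Ocal_v^1)(u,u)\ne0$. So $\varphi_v\otimes u\otimes u$ has non-zero image in $\sigma^\vee$.

If $v\nmid D$ this is what we need. If $v\mid D$, the image is moreover fixed by $\Ocal_{1,v}^\times$, so it pairs non-trivially with the new vector of $\sigma=\pi_{1,v}$.
\end{proof}

We now look for a CM point of small discriminant at which $\lambda$ does not vanish. Let $\Ocal_v^\vee$ be the dual of $\Ocal_v$ for $\psi(\mathrm{tr}(x\bar y))$. The finite part of $\varphi$ is an eigenvector of $\rho(\Lambda)$, where
$$
\Lambda=\prod_v(\Ocal_v^\vee\oplus\Ocal_v)\subset\hat W
$$
is a self-dual lattice. Put $m_0=N\cdot|\mathrm{disc}(F)|$. Since $m_0\Ocal_v^\vee\subseteq\Ocal_v\subseteq\Ocal_v^\vee$, there is a maximal order $\Ocal_3\subset B_3$ with $m_0\hat\Ocal_3\Lambda\subseteq\Lambda$.

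The archimedean part $\varphi_\infty$ is the Gaussian attached to the complex structure $J_0\in\mathrm{SO}(2)^d\subset B_3\otimes\R$, whose sign is fixed by $\langle w,J_0w\rangle>0$ at each real place. Let $\delta_0\le N$ be the product of the rational primes below $D$, and let $\delta$ be given by Lemma \ref{LemmaCM}.

\begin{lemma}\label{LemmaPoint} There are $h\in B_3^+(\A)$, a positive integer $m\le N^{O(1)}$, and $\iota\in B_3$ such that
$$
\lambda(h)\neq0,\qquad h_\infty^{-1}\iota h_\infty=m\sqrt\delta\,J_0,\qquad h_f^{-1}\iota h_f\Lambda\subseteq\Lambda .
$$
\end{lemma}
\begin{proof} The function $\lambda$ is invariant under the centre and under the rational elements of $B_3^+(\A)$. As $B_3$ is a division algebra, $|\lambda|$ attains its positive maximum at some $h^*$. On $\SL_2(\R)^d$, the function $y\mapsto\lambda(h^*y)$ comes from a holomorphic function $\Psi$ of parallel weight $2$ on the product of $d$ upper half planes. Maximality says that $|\Psi(z)|\prod_k\mathrm{Im}\,z_k\le|\Psi(i,\dots,i)|$. By Cauchy's estimates there is $\epsilon>0$, depending only on $d$, such that $\lambda(h^*y)\ne0$ for all $y\in M_2(\R)^d$ within $\epsilon$ of the identity.

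All primes dividing $D$ ramify in $F(\sqrt{-\delta})$, so there is $\iota_0\in B_3$ with $\iota_0^2=-\delta$. Choose $h_0\in B_3^\times(\A)$ such that $h_0^{-1}\iota_0h_0$ has infinite part $\sqrt\delta J_0$ and finite part in $\hat\Ocal_3$. Multiply $h^*$ by a positive real scalar so that $|\nr(h^*)|_\A=|\nr(h_0)|_\A$.

Consider the elements $y=(h^*)^{-1}\beta h_0$ with $\beta\in B_3$ and $y_f\in\hat\Ocal_3$. Their infinite parts form a lattice in $M_2(\R)^d$ with the same covolume as $\Ocal_3$, which is $O(N)$. If $\beta\ne0$ then $\nr(\beta)\ne0$, and the product formula shows that
$$
m_1:=\prod_{v\mid\infty}|\det y_v|
$$
is the norm of the integral ideal generated by $\nr(y_f)$. In particular the non-zero lattice vectors have length $\gg1$. By Minkowski's second theorem the covering radius is $O(N)$. So we can choose $\beta$, and a real number $0<t\ll N$, such that $y_\infty/t$ is within $\epsilon$ of the identity. Then $m_1\le N^{O(1)}$ and $m_1y_f^{-1}\in\hat\Ocal_3$.

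Now take $h=h^*y_\infty=\beta h_0y_f^{-1}$, $m=m_0m_1$ and $\iota=m\beta\iota_0\beta^{-1}$.
\end{proof}

Fix $h,m,\iota$ as in the lemma, and fix $g=(1,b_0,h)\in\HH(\A)$. For $\varphi'$ in the finite part of $\Scal$, write $\theta_g(\varphi')=\theta(\omega(g)(\varphi_\infty\otimes\varphi'))$. Put $\hat\Ocal=\prod_v\Ocal_v$ and $r=4d$. For a positive integer $Q$, let $\Scal_Q$ be the space of functions on $Q^{-1}\hat\Ocal/Q\hat\Ocal$. It has dimension $Q^{2r}$.

\begin{lemma}\label{LemmaHeight} Let $Q_1\le N^{O(1)}$ be a positive integer. There are $\Omega\in\C^\times$ and a number field $K$ such that $\theta_g(\varphi')/\Omega$ is an integer of $K$ for every $\{0,1\}$-valued $\varphi'\in\Scal_{Q_1}$, and
$$
\prod_{\sigma:K\to\C}\ \max_{\varphi'}\big|\sigma(\theta_g(\varphi')/\Omega)\big|\le N^{O([K:\Q])},
$$
where the maximum is over these $\varphi'$.
\end{lemma}
\begin{proof} The lattice $\Gamma=W\cap g_f\Lambda$ has rank $2r$ over $\Z$, is self-dual for $\mathrm{Tr}_{F/\Q}\langle\,,\rangle$, and is stable under $\iota$. The quadratic form $q(w)=\mathrm{Tr}_{F/\Q}\langle w,\iota w\rangle$ is positive definite and integral on $\Gamma$, with determinant $(m^2\delta)^r$. So $\Gamma$ has a basis on which $q\le N^{O(1)}$.

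Apply Gram--Schmidt over $\Q(\iota)$ and clear denominators. This gives $e_1,\dots,e_r\in\Gamma$, with $q(e_k)\le N^{O(1)}$, such that $W$ is the orthogonal sum of the planes $\Q(\iota)e_k$. The lattice
$$
\Gamma_0=\bigoplus_k\Big(\Z e_k\oplus\Z\,\frac{\iota e_k}{q(e_k)}\Big)
$$
is self-dual. With $Q_0=\prod_kq(e_k)$ we have $Q_0\Gamma_0\subseteq\Gamma$, and by duality $Q_0\Gamma\subseteq\Gamma_0$.

Consider the Schr\"odinger model given by this symplectic basis. The vector $\omega(g_\infty)\varphi_\infty$ is a Gaussian for the complex structure $\iota/(m\sqrt\delta)$. Hence it is a multiple of $\exp(\pi i\sum_k\tau_kx_k^2)$ with $j(\tau_k)=j(m\sqrt{-\delta}/q(e_k))$. By Lemma \ref{LemmaCM}, each $j(\tau_k)$ has height $O(\log N)$.

Let $e\neq0$ be a vector such that $\omega(g_f)e$ is a multiple of $\one_{\hat\Z^r}$ in this model. Summing over $\Q^r$, we find $\Omega_0\neq0$ such that for all $w\in g_f^{-1}W$
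\begin{equation}\label{EqnProduct}
\theta_g(\rho(w)e)=\Omega_0\cdot\zeta\cdot\prod_{k=1}^ru_{\alpha_k,\beta_k}(\tau_k).
\end{equation}
Here the root of unity $\zeta$ and the rational numbers $\alpha_k,\beta_k$ depend on $w$.

Now return to the original local models. Put $Q=2Q_0Q_1$ and $\Lambda_0=g_f^{-1}\hat\Gamma_0$, so that $Q\Lambda\subseteq2\Lambda_0$ and $\Lambda_0\subseteq Q^{-1}\Lambda$. The space $\Scal_Q\supseteq\Scal_{Q_1}$ consists of the vectors fixed by $\rho(Q\Lambda)$, so it contains $e$. The operators $\rho(w)$ with $w\in Q^{-1}\Lambda$ act irreducibly on it, by monomial matrices whose non-zero entries are roots of unity.

The line $\C e$ is the image of $\sum_{w\in\Lambda_0/Q\Lambda}\pm\rho(w)$ for suitable signs. Applying this operator to a delta function, we may assume that every value of $e$ is a sum of at most $Q^{4r}$ roots of unity. Schur orthogonality, for the standard Hermitian product on $\Scal_Q$, gives
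$$
Q^{2r}(e,e)\cdot\varphi'=\sum_{w\in Q^{-1}\Lambda/Q\Lambda}(\varphi',\rho(w)e)\,\rho(w)e,
$$
where we take the representatives $w$ in $g_f^{-1}W$.

Apply $\theta_g$ and put $\Omega=\Omega_0/(Q^{2r}(e,e))$. If $\varphi'$ is $\{0,1\}$-valued, then \eqref{EqnProduct} shows that $\theta_g(\varphi')/\Omega$ is a sum of at most $Q^{10r}$ terms of the form $\zeta\prod_ku_{\alpha_k,\beta_k}(\tau_k)$. By Lemma \ref{LemmaSiegel} it is an algebraic integer, and
$$
|\sigma(\theta_g(\varphi')/\Omega)|\le N^{O(1)}\prod_k\max\{1,|\sigma j(\tau_k)|\}^{1/24}.
$$
Let $K$ contain these finitely many numbers and the $j(\tau_k)$. Multiplying over $\sigma$ and using the bound for the heights of the $j(\tau_k)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropJL}] Choose a prime $\lf\nmid\Nf$ of norm $N^{O(1)}$ to which Lemma \ref{LemmaReps} applies for both $B_1$ and $B_2$. In each narrow ideal class $C$ choose a prime $\lf_C\nmid\lf\Nf$ of norm $N^{O(1)}$. Let $t_C$ be the matrix $\diag(\varpi_{\lf_C},1)$ at $\lf_C$, in either algebra. Put $Q_1=(\Nm\lf\prod_C\Nm\lf_C)^2$, and let $\Sigma$ be the set of $s\in\SL_2(F_\lf)$ with $\lf s$ integral.

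Every point of $X_{(1)}$ has a representative in some $\hat B_1^1t_C$. By Lemma \ref{LemmaReps} it has one of the form $a=t_Cs$ with $s\in\Sigma$. For this $a$, the integral \eqref{EqnI} is a sum over $B_2^1\backslash\hat B_2^1b_{0,f}t_C^{-1}/\hat\Ocal_2^1$. By Lemmas \ref{LemmaReps} and \ref{LemmaEigen} we obtain
\begin{equation}\label{EqnMatrix}
\lambda(h)\phi_1(a)=\sum_b\frac1{w_b}\,\theta_g\big(\one_{a\hat\Ocal\bar b}\big)\,\phi_2(b_0b).
\end{equation}
Here $b$ runs over $N^{O(1)}$ elements of $t_C^{-1}\Sigma$, and $w_b$ is the order of a finite subgroup of $B_2^1$. All the $w_b$ divide a fixed integer $w\ll1$. All the functions $\one_{a\hat\Ocal\bar b}$ lie in $\Scal_{Q_1}$.

Let $\Omega$ and $K$ be given by Lemma \ref{LemmaHeight}, and put $\mu=w\lambda(h)/\Omega\ne0$. By \eqref{EqnMatrix}, $\mu\phi_1(a)$ is an integer of $K$ for every $a$. The values of $\phi_1$ have no common factor, so $\mu$ is itself an integer of $K$. Since $\phi_1$ and $\phi_2$ are $\Z$-valued, applying an embedding $\sigma$ to \eqref{EqnMatrix} gives
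$$
|\sigma\mu|\cdot\max|\phi_1|\le N^{O(1)}\max_{\varphi'}\big|\sigma(\theta_g(\varphi')/\Omega)\big|\cdot\max|\phi_2|.
$$
Multiply over $\sigma$, and use $\prod_\sigma|\sigma\mu|\ge1$ together with Lemma \ref{LemmaHeight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm4}] Passing to a fixed totally real quadratic extension does not decrease the product, and replaces $N$ by a number that is $O(N^2)$. So we may assume that $d$ is even. We may also assume that $E$ has a multiplicative prime. At such primes $\nu_\pf(\Delta)=-\nu_\pf(j(E))$, so the product is bounded when $j(E)\in\mathcal J$. Assume therefore that $j(E)\notin\mathcal J$.

Let $D$ be the product of the multiplicative primes that are odd and unramified over $\Q$, omitting one of them if their number is odd. Apply Proposition \ref{PropRT} repeatedly, adding two primes at a time. There are $O(\log N)$ steps, so the implied constants contribute $N^{O(1)}$ in total. With \eqref{EqnNorms} and Proposition \ref{PropJL} we get
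$$
\prod_{\pf\mid D}\nu_\pf(\Delta)\le N^{O(1)}\frac{\|\phi_{(1)}\|^2}{\|\phi_D\|^2}\le N^{O(1)}.
$$
Each of the $O(1)$ remaining primes has $\nu_\pf(\Delta)\ll\log\Nm\Delta\ll N^{O(1)}$ by \cite{vK}.
\end{proof}

\section{The largest prime factor of $f(n)$}

We first treat a binary form $\Phi$ as in Theorem \ref{Thm3}. Let $G$ be a cubic factor with non-zero discriminant and with coefficients in $O_F$, where $F$ is totally real. From now on, implied constants may depend on $\Phi$ and $G$. Let $x,y$ be coprime integers with $\Phi(x,y)\ne0$ and $X=\max\{|x|,|y|\}\ge16$. Put
$$
R=\max\{16,\rad(\Phi(x,y))\},\qquad P=\max\{16,\Pcal(\Phi(x,y))\}.
$$
Note that $G(x,y)$ divides a fixed non-zero multiple of $\Phi(x,y)$.

\begin{lemma}\label{LemmaFew} For $M\ge2$, the number of primes $\pf$ of $F$ with $\nu_\pf(G(x,y))>M$ is $\ll1+\log R/\log M$.
\end{lemma}
\begin{proof} Let $G_2$ and $G_3$ be the quadratic and cubic covariants of $G$. They have integral coefficients and satisfy the classical identity $4G_2^3=G_3^2+27\,\mathrm{disc}(G)G^2$. As in \cite{BD}, consider the elliptic curve
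$$
E:\quad V^2=U^3-3G_2(x,y)U+G_3(x,y).
$$
This equation has discriminant $2^43^6\,\mathrm{disc}(G)G(x,y)^2$, and $c_4=144\,G_2(x,y)$.

Let $\pf\nmid6\,\mathrm{disc}(G)$. Then $G$ and $G_2$ have no common projective zero modulo $\pf$. So $E$ has good reduction at $\pf$ unless $\pf\mid G(x,y)$, and in that case the reduction is multiplicative with $\nu_\pf(\Delta)=2\nu_\pf(G(x,y))$. At the finitely many other primes the exponent of the conductor is bounded. Thus $N\ll R^{[F:\Q]}$, and the lemma follows from Theorem \ref{Thm4}.
\end{proof}

Let $k$ be the splitting field of $G$ over $F$, and let $L_1,L_2,L_3$ be linear forms over $O_k$ whose product is proportional to $G$. The choice of $M$ in the next proof is the one made in \cite{Pasten26}.

\begin{lemma}\label{LemmaApprox} Fix $c\in k^\times$ and $i\neq j$, and let $\xi=cL_i(x,y)/L_j(x,y)$. If $\xi\ne1$, then for every place $v$ of $k$
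$$
-\log|1-\xi|_v\le(\Nm v)^2\cdot\log_2X\cdot\exp\left(O\left(\sqrt{(\log R)\log_2P}\right)\right).
$$
\end{lemma}
\begin{proof} Let $M=\exp(\sqrt{(\log R)\log_2P})$. Let $S$ be the set of primes of $k$ lying over some $\pf$ with $\nu_\pf(G(x,y))>M$. By Lemma \ref{LemmaFew}, and since $\log_2P\le\log R$, we have
$$
\#S\ll\sqrt{\frac{\log R}{\log_2P}}.
$$
For $\Pf\notin S$ we have $|\nu_\Pf(\xi)|\ll M$. The primes $\Pf$ that lie in $S$ or have $\nu_\Pf(\xi)\neq0$ satisfy $\sum\log\Nm\Pf\ll\log R$.

By Dirichlet's unit theorem, every $\gamma\in k^\times$ has a unit multiple of height $\ll1+\sum_\Pf|\nu_\Pf(\gamma)|\log\Nm\Pf$. Let $h_k$ be the class number of $k$. For $\Pf\in S$ we can thus choose a generator $\gamma_\Pf$ of $\Pf^{h_k}$ with height $O(\log P)$. We can then write
$$
\xi=\varepsilon\cdot\xi_0\cdot\prod_{\Pf\in S}\gamma_\Pf^{\lfloor\nu_\Pf(\xi)/h_k\rfloor}
$$
with a unit $\varepsilon$ and with $h(\xi_0)\ll M\log R$.

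Apply Theorem \ref{ThmLFL} to $\xi_0$, the $\gamma_\Pf$, and a fixed system of fundamental units. As $h(\xi)\ll\log X$, we get
$$
-\log|1-\xi|_v\ll(\Nm v)^2\cdot\log_2X\cdot M\log R\cdot\big(O(\log P)\big)^{\#S}.
$$
The definition of $M$ and the bound for $\#S$ give the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}] Let $f_0\in O_F[x]$ be a factor of $f$ over $F$ as in the definition of admissibility. Put $G=y^3f_0(x/y)$ and $\Phi=y^{1+\deg f}f(x/y)$. Whether $f_0$ has degree $2$ or $3$, the form $G$ is a cubic factor of $\Phi$ with non-zero discriminant. We take $(x,y)=(n,1)$, so that $\Phi(n,1)=f(n)$.

Let $\alpha\neq\beta$ be roots of $f_0$, and let $\xi=(n-\alpha)/(n-\beta)$. At an archimedean place $v$ we have $-\log|1-\xi|_v\gg\log n$ for large $n$. Lemma \ref{LemmaApprox} gives
\begin{equation}\label{EqnHybrid}
(\log_2n)^2\ll(\log R)\log_2P .
\end{equation}
In particular $R$, and hence $P$, tends to infinity with $n$. So for large $n$ we have $R=\rad(f(n))$ and $P=\Pcal(f(n))$, and \eqref{EqnHybrid} is the first assertion.

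For the second we may assume $\log R\le(\log_2n)^2$. Then $\log_2P\le\log_2R\le2\log_3n$, and \eqref{EqnHybrid} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}] We may assume $P\le(\log_2n)^2$, so that $\log_2P\ll\log_4n$. Chebyshev's estimate gives $\log R\ll P$. Now apply \eqref{EqnHybrid}.
\end{proof}

\section{Binary forms}

\begin{proof}[Proof of Theorem \ref{Thm3}] We keep the notation introduced before Lemma \ref{LemmaApprox}. The forms $L_i$ are pairwise non-proportional, so $c_1L_1+c_2L_2=L_3$ for some $c_1,c_2\in k^\times$. Put
$$
\xi=c_1\frac{L_1(x,y)}{L_3(x,y)},\qquad\text{so that}\qquad1-\xi=c_2\frac{L_2(x,y)}{L_3(x,y)}\ne0 .
$$
As $x$ and $y$ are coprime, $h(1-\xi)=\log X+O(1)$. The places $v$ with $|1-\xi|_v<1$ are archimedean or divide a fixed multiple of $\Phi(x,y)$. There are $O(\log R)$ of them, and each has $\Nm v\le P^{O(1)}$. So for large $X$ one of them satisfies $-\log|1-\xi|_v\gg\log X/\log R$. Lemma \ref{LemmaApprox} and Chebyshev's estimate now give
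$$
\log_2X\ll\log P+\sqrt{(\log R)\log_2P}\ll\sqrt{P\log_2P}.
$$
We conclude as in the proof of Theorem \ref{Thm1}.
\end{proof}

\end{document}
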